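# Singular hyperbolicity is $C^1$-dense among three-dimensional vector fields: a conjecture of Crovisier and Yang

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that on every closed three-manifold the singular hyperbolic vector fields contain a dense open subset of the space of $C^1$ vector fields. This answers a conjecture of Crovisier and Yang. The proof goes through Lipschitz vector fields which are uniformly hyperbolic but have creases. The creases are then expelled from the chain recurrent set.

**Résumé.** Sur toute variété fermée de dimension trois, les champs singulièrement hyperboliques contiennent un ouvert dense de l'espace des champs $C^1$, comme l'ont conjecturé Crovisier et Yang. La preuve passe par des champs lipschitziens hyperboliques présentant des plis, que l'on chasse ensuite de l'ensemble récurrent par chaînes.

## 1. Introduction

Two obstructions to the density of hyperbolicity are known for three-dimensional flows. The first is the Lorenz attractor, which led Morales, Pacifico and Pujals [MPP] to the notion of singular hyperbolicity. The second is the homoclinic tangency, which is locally dense in the $C^r$ topology for $r\ge2$ [Ne]. Palis [Pa] conjectured that there is no other.

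In the $C^1$ topology, this was proved by Pujals and Sambarino [PS] for surface diffeomorphisms, by Arroyo and Rodriguez Hertz [AR] for non-singular flows, and by Crovisier and Yang [CY1, CY2] in general. The last authors asked whether tangencies are needed at all.

**Conjecture** (Crovisier–Yang [CY1, CY2]). *Every vector field on a closed three-manifold is a $C^1$-limit of singular hyperbolic vector fields.*

We prove this conjecture. Its non-singular case is the density of hyperbolicity, which contains by suspension Smale's conjecture for surface diffeomorphisms.

The closest earlier result is Moreira's theorem [Mo] that regular Cantor sets have no $C^1$-stable intersection (see also [MMP]). It deals with the tangencies of a given horseshoe. It does not exclude the other scenarios described in [ABCD], nor wild classes containing singularities. The obstruction to domination has been studied through a critical set in [PR, CP].

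## 2. Precise statements

Let $M$ be a closed Riemannian three-manifold. A vector field $X$ has a flow $\varphi_t$, and a linear Poincaré flow $\psi_t$ on the normal bundle of its regular points. Along a given orbit, $\psi_{s,t}$ denotes the latter from time $s$ to time $t$. Smooth means $C^\infty$.

An invariant set of regular points is *dominated* if its normal bundle splits into continuous invariant line bundles $E\oplus F$ with $\|\psi_\ell|E\|\le\frac12\|\psi_\ell|F\|$ for some $\ell$. A point is *attainable* from another if it can be reached by $\varepsilon$-pseudo-orbits for every $\varepsilon>0$. A *class* is a chain recurrence class.

A *singular hyperbolic attractor* is a transitive attractor whose tangent flow has a dominated splitting $E^{ss}\oplus E^{cu}$, contracts $E^{ss}$ and expands area in $E^{cu}$. Repellers are defined by reversing time. The field is *singular hyperbolic* if its chain recurrent set is a finite disjoint union of hyperbolic sets and of such attractors and repellers.

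**Main Theorem.** *The singular hyperbolic vector fields contain a dense open subset of the space of $C^1$ vector fields on $M$.*

**Corollary.** *For a dense open set of $C^1$ vector fields on $M$, the chain recurrent set is a finite union of robustly transitive sets. Every $C^2$ field in this set has finitely many physical measures, whose basins cover almost all of $M$.*

The first assertion follows from the Main Theorem and [CY2, Corollary 1.1]. The second then follows from [BR, APPV, AAPP].

The Main Theorem is the combination of two independent results.

**Theorem 1.** *Singular classes. – For a $C^1$-generic vector field, every class containing a singularity is a hyperbolic singularity, a singular hyperbolic attractor or a singular hyperbolic repeller.*

**Theorem 2.** *Non-singular classes. – Every vector field satisfying the conclusion of Theorem 1 is a $C^1$-limit of robustly singular hyperbolic vector fields.*

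Besides classical hyperbolic theory and Franks' lemma, we use the following results.

**(K1)** [CY1, CY2] Every field is a $C^1$-limit of robustly singular hyperbolic fields or of fields with a homoclinic tangency. For a generic field, a non-trivial class which contains a singularity and whose regular part is dominated is a singular hyperbolic attractor or repeller ([CY2, Theorem A] and [GY, Theorem C]).

**(K2)** ([GY, BC]; see [CY2, Theorem 8.2]) For a generic field, let a non-trivial class contain a singularity with one-dimensional unstable manifold. Then the class is the closure of each unstable separatrix, and it contains every point attainable from it.

**(K3)** [AR] For a $C^2$ field, a dominated non-singular compact invariant set whose periodic orbits are hyperbolic saddles is the union of a hyperbolic set and finitely many normally hyperbolic irrational tori.

**(K4)** Connecting lemmas.

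(a) [Ha, We] Let $z$ be a regular non-periodic point of $X$, and $\mathcal U$ a neighborhood of $X$. There are $\rho>1$, $T>0$ and neighborhoods $\mathcal V$ of $X$ and $O$ of $z$ with the following property. Let $Y\in\mathcal V$, let $B(y,\rho r)\subset O$, and let $a,b$ lie outside the tube $\varphi^Y_{[0,T]}(B(y,\rho r))$. If the forward orbit of $a$ and the backward orbit of $b$ meet $B(y,r)$, then some field of $\mathcal U$, equal to $Y$ outside the tube, has an orbit from $a$ to $b$.

(b) ([BC]; see [GY] for flows) Suppose that all singularities and periodic orbits are hyperbolic, and that $y$ is attainable from one of them, $a$. Then an arbitrarily small perturbation makes $W^u(a)$ meet any given neighborhood of $y$. With (a), one can thus connect $W^u(a)$ to the stable manifold of any attainable singularity or periodic orbit.

**(K5)** (Pesin–Katok [Ka]; see [LY, BCLLY] for singular flows) Let $\mu$ be an ergodic measure of a smooth field, not carried by a singularity, with normal exponents $\chi^-\le\chi^+$. If $\chi^+<0$, it is carried by a sink. If $\chi^-<0<\chi^+$, it is a limit of measures on saddles whose stable manifolds meet unstable manifolds of points of $\operatorname{supp}\mu$.

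**Insertions.** Let $D$ be a small normal disc of a smooth field $Y$ whose *box* $\varphi_{[0,1]}(D)$ is embedded. Let $h=\mathrm{id}+u$, with $u$ compactly supported in $D$ and $\operatorname{Lip}u\le\frac12$. In flow-box coordinates, add to $Y$ the field
$$\tau'(t)\,u\circ(\mathrm{id}+\tau(t)u)^{-1},$$
where $\tau$ is a smooth step from $0$ to $1$. This composes the holonomy with $h$, and we say that $h$ has been *inserted*. The added field has Lipschitz norm at most $C\operatorname{Lip}u+C'\|u\|_0$. Here $C$ depends only on $\|Y\|_{C^1}$, and the second term will always be negligible.

**Outline.** The proof has three parts.

- Section 3 makes the non-singular dynamics uniformly hyperbolic by inserting piecewise affine maps. It adapts the towers of [BC], Thurston's jiggling [Th], and the way domination is obtained for discontinuous cocycles [Co]. The key point is that each insertion increases the Lyapunov exponent.
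- Section 4 expels the creases. The growth estimate comes from billiards [Ch]. The last step follows Moreira's idea [Mo] of distorting gaps along a non-recurrent piece of orbit.
- Section 5 proves Theorem 1 by trapping a separatrix, as in [Po, GY]. It needs a closing lemma, in the spirit of [Pu, Ma], which also captures a prescribed orbit.

## 3. Hyperbolicity for creased vector fields

A *creased field* is obtained from a smooth one by inserting piecewise affine homeomorphisms in finitely many disjoint boxes. It may then be modified smoothly outside the boxes. The edges of the affine pieces are the *creases*.

A piece of orbit, together with a choice of adjacent affine piece at each crease it meets, determines a smooth extension of its holonomy, called a *branch*. We denote its derivative by $B_{s,t}$. Statements about orbits are meant for all such choices.

The field is *admissible* on a non-singular compact set $U$ if the following hold along the complete orbits in $U$.

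- **(A1)** The cocycle $B$ is uniformly hyperbolic, with lines $E^s,E^u$.
- **(A2)** The direction of a crease met by the orbit differs from $E^s$ and $E^u$, and is never carried to the direction of a crease met later.

An *$\varepsilon_1$-collapse* is a triple $s<t<u$ such that $\|B_{s,u}\|<\varepsilon_1\|B_{t,u}\|\,\|B_{s,t}\|$.

In this section $X$ is smooth with hyperbolic periodic orbits. The set $\Lambda$ is compact and invariant, and contains no singularity, sink, source or normally hyperbolic irrational torus.

**Proposition 3.1.** *Let $\varepsilon_1>0$ be small. After an arbitrarily $C^1$-small smooth perturbation near $\Lambda$ which does not change $X$ up to orbit equivalence, the following holds. For every small enough compact neighborhood $U$ of $\Lambda$ there is a creased field $Y$, admissible on $U$, such that:*

- *$Y-X$ has Lipschitz norm $O(\varepsilon_1^2)$, is arbitrarily $C^0$-small, and is supported arbitrarily near $U$;*
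- *every complete orbit in $U$ which meets a crease has an $\varepsilon_1$-collapse.*

### 3.1. Markers

Along each orbit, $\kappa(s,t)=\log(\|\psi_{s,t}\|\,\|\psi_{s,t}^{-1}\|)$ is a pseudo-distance on $\mathbb R$. A *hit* of a union of discs $G$ is a time at which the orbit lies in $G$. It is *interior* if the orbit is not on $\partial G$ at that time.

**Lemma 3.2.** *Let $Q\subset\Lambda$ be compact and invariant. Let $d$ be $\kappa$, or $|t-s|$ if $Q$ has no periodic orbit. Assume that, on $Q$, all time intervals of length $N$ have $d$-diameter larger than $40K$.*

*Then there are an arbitrarily small neighborhood $O$ of finitely many saddles, and a finite union $G$ of disjoint, arbitrarily small closed normal discs near $Q$, such that along every orbit of $Q$:*

1. *at most two hits are on $\partial G$;*
2. *two hits with no interior hit between them are at distance $d>K$;*
3. *every point outside $O$ has an interior hit in $(0,N+3)$.*

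*Proof.* The saddles are the periodic orbits of $Q$ of period at most $2N+6$. By their hyperbolicity there is $T$ such that $d(s,t)>K$ whenever $t-s>T$ and the orbit stays near them during $[s,t-N-3]$. Take $O$ so small that $\overline O$ meets no other periodic orbit of period at most $T+N+3$.

Call a piece of orbit *short* if its length is at most $N+3$, or if it starts in $\overline O$ and its length is at most $T$. Given (3), it suffices to obtain (2) for short pieces.

This weaker property is stable under small changes of $\partial G$, and a generic change gives (1). Indeed, the triples of distinct points of the discs lying on one orbit form countably many surfaces in a six-dimensional manifold. The three-dimensional set $(\partial G)^3$ generically avoids them, and $\partial G$ generically avoids the countably many periodic orbits.

Each $z\in Q\setminus O$ is the center of a normal disc $D$ so small that:

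- the tube $\varphi_{[0,N+2]}(D)$ is embedded and contains every short piece whose ends it contains;
- there are eleven times in $[1,N+1]$ at mutual distances larger than $3K$ for all points of $D$.

By compactness it suffices to treat finitely many such discs in turn, enlarging $G$ so that each point of $D\cap Q$ has an interior hit in $(0,N+2)$.

Let $x\in D\cap Q$ have no such hit. At most four of its hits are not separated from this interval by an interior hit: two on $\partial G$, and one interior hit on each side. So seven of the eleven times are at distance at least $3K/2$ from all four. For points near $x$, these seven times are at distance larger than $K$ from every hit joined to them by a short piece without interior hits.

Cover the compact set of these points $x$ by slightly enlarged and rounded hexagons of a fine tiling. Each meets at most six others, so we can assign to each one of its seven times, with different times for overlapping hexagons. Slide them along the flow to these times, add them to $G$, and restore (1). ∎

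**Lemma 3.3.** *Given $K'$, a perturbation as in Proposition 3.1 ensures that, for some $N$, all time intervals of length $N$ on $\Lambda$ have $\kappa$-diameter larger than $K'$.*

*Proof.* Let $Q$ be the union of the orbits of $\Lambda$ of $\kappa$-diameter at most $3K'+3$. It is compact and has no periodic orbit. Fix a small $a>0$ and then a large $n$.

Lemma 3.2 gives disjoint thin tubes $\varphi_{[0,20n]}(G_i)$, and bump functions $\beta_i$ on $G_i$, such that every orbit of $Q$ crosses some set $\{\beta_i=1\}$. We may assume that $\kappa(s,t)$ varies by less than $1/10$ across each tube. Let $t_i\in[0,20n]$ maximize $\kappa(0,\cdot)$ on one orbit of the $i$-th tube.

In a part of the tube avoiding the times $0$ and $t_i$, use the coordinates $w$ given by holonomy from $G_i$. Insert $n$ copies of
$$w\mapsto\big(w_1,\;w_2+a\,r\,\beta_i(w)\sin(w_1/r)\big),$$
then $n$ copies of its inverse. Then do the same with $\cos$ in place of $\sin$. As $r\to0$, the $C^1$-size is $O(ae^{3K'})$. The holonomy across the tube is unchanged, so the new field is orbit equivalent to $X$.

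Suppose that an orbit of the new set $\Lambda$ has diameter at most $K'$. On the corresponding old orbit, each time spent in a tube is within $K'+1$ of the entrance time, by the choice of $t_i$. So the old orbit lies in $Q$, and crosses some set $\{\beta_i=1\}$. There one of the two accumulated shears has size at least $an/2$, while the old holonomy has $\kappa\le3K'+4$. For large $n$ this is a contradiction. Compactness now gives $N$. ∎

### 3.2. Proof of Proposition 3.1

Let $M_0$ be a large universal constant, and put
$$\varepsilon=\varepsilon_1^2,\qquad\theta=M_0^{-21}\varepsilon,\qquad K=4\log(1/\theta).$$
Apply Lemma 3.3 with $K'=40K$, then Lemma 3.2 to $\Lambda$ and $\kappa$. The time between two hits is at least a constant times $K$, so the boxes over $G$ are disjoint.

For a matrix $A$ with $\|A\|\,\|A^{-1}\|\ge e^K$, let $e^s(A)$ be its most contracted line and $e^u(A)$ the major axis of the image of the unit disc. If a unit vector $v$ makes an angle $\alpha\ge\theta/2$ with $e^s(A)$, then
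$$|Av|\ge\|A\|\sin\alpha,\qquad\angle(Av,e^u(A))\le\theta^2.\tag{3.1}$$

**Directions.** For $x\in G\cap\Lambda$, let $\mathcal E^u(x)$ be the set of lines $e^u(\psi_{s,0})$, where $s<0$ is a hit with no interior hit in $(s,0)$. If $x$ has no interior hit in the past, it lies on the unstable manifold of one of the saddles. We then allow $s=-\infty$ and take the tangent line of that manifold. Define $\mathcal E^s(x)$ symmetrically.

These sets have at most three elements and depend upper semicontinuously on $x$. Let $F$ be the compact set where some line of $\mathcal E^u$ makes an angle at most $\theta$ with some line of $\mathcal E^s$.

**Insertions.** Cover $G\cap\Lambda$ by finitely many open sets $V_x$, on whose closures $\mathcal E^u,\mathcal E^s$ lie within $\theta/10$ of $\mathcal E^u(x),\mathcal E^s(x)$. For each $x$, choose $a=M_0^{2i}\theta$ with $1\le i\le10$ so that none of the nine angles between $\mathcal E^u(x)$ and $\mathcal E^s(x)$ lies in $(a/M_0,aM_0)$.

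Take a fine equilateral triangulation, so that each vertex star near $\Lambda$ lies in some $V_x$. Move the vertices one at a time, by less than a tenth of the mesh. Each vertex has six edges and there are at most six lines to avoid. We can therefore make every edge have an angle at least $c$ with these lines, where $c>0$ is universal. Choose in the same way an apex near the center of each triangle.

On a triangle contained in $V_x$, define its *bend*
$$h(y)=y+a\,\phi(y)\,w.$$
Here $\phi$ is the pyramid function with this apex and with height equal to the mesh, and $w$ is a unit vector at a definite angle from $\mathcal E^u(x)$. On each affine piece, $Dh$ turns each line of $\mathcal E^u$ by an angle comparable to $a$. By the choice of $a$ and $M_0$,
$$\|Dh-I\|\le\varepsilon,\qquad\angle(Dh\,e^u,e^s)\ge10\theta\quad\text{for all }e^u\in\mathcal E^u,\ e^s\in\mathcal E^s.\tag{3.2}$$

Let $V$ be a neighborhood of $F$. The field $Y$ is obtained by inserting the bends of the triangles contained in $G$ which meet $V\cap U$. We choose $V$ small, then $U$, then the mesh.

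**The limit cocycle.** Say that a hit of a $Y$-orbit is *selected* if it occurs in a triangle contained in $G$. In the limit above, complete orbits in $U$ converge to *labelled orbits*. A labelled orbit consists of an orbit of $\Lambda$, a set of selected hits containing all the interior ones, and a matrix $H$ inserted at each selected hit.

Selected hits cut the orbit into blocks. If $e^u,e^s$ are the lines of the blocks before and after a selected hit, then one of the following holds:

- $H=I$ and $\angle(e^u,e^s)\ge\theta$;
- the hit is in $F$, $\|H-I\|\le\varepsilon$ and $\angle(He^u,e^s)\ge10\theta$.

Labelled orbits form a compact flow. Blocks have bounded length except near the saddles, so (3.1) and the cone criterion show that the cocycle $B$ with the inserted matrices is dominated. To prove that it is hyperbolic, it suffices to show that its exponents satisfy $\chi_B^-<0<\chi_B^+$ for every ergodic measure.

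If almost surely all the matrices $H$ are trivial, the support of the measure projects to a dominated subset of $\Lambda$. This subset is hyperbolic by (K3).

Otherwise non-trivial matrices have frequency $f>0$. By Lemma 3.2(1) and recurrence, almost every orbit misses $\partial G$. On such an orbit $\mathcal E^u$ and $\mathcal E^s$ are single lines, so their angle is at most $\theta$ wherever $H\ne I$.

Let $S_1,S_2,\dots$ be the unperturbed products between consecutive non-trivial matrices. By (3.1) they have $\kappa\ge K$, and their lines $e^s,e^u$ are $O(\theta^2)$-close to those of their first and last blocks. In the singular value decomposition of each $S_j$, split the diagonal factor into two square roots. Grouping the factors at each junction gives
$$\|S_n\cdots S_1\|\le(2\theta)^{n-1}\prod\|S_j\|.$$
On the other hand, (3.1) gives
$$\|S_nH_{n-1}\cdots H_1S_1\|\ge(8\theta)^{n-1}\prod\|S_j\|.$$
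Thus the top exponent increases by at least $f\log4$, while the sum of the exponents changes by at most $3\varepsilon f$. The unperturbed exponents satisfy $\chi^-\le0\le\chi^+$ by (K5). Hence $\chi_B^-<0<\chi_B^+$.

Hyperbolicity passes to nearby sequences of matrices, which proves (A1).

**Transversality.** Fix $V$. At every selected hit, either (3.2) holds or the point is outside $F$. So a vector which leaves a hit at an angle at least $\theta/2$ from $\mathcal E^s$ arrives at every later hit near $\mathcal E^u$, by (3.1), and it does not lie in $E^s$. This applies to $E^u$ and to the crease directions. Since creases make a definite angle with $\mathcal E^u$, we obtain (A2).

**Collapses.** Consider a labelled orbit which meets $F$ at time $0$. There are $s<0<u$, with at most three hits in $(s,u)$, such that
$$\|\psi_{s,u}\|\le3\theta\|\psi_{0,u}\|\,\|\psi_{s,0}\|.$$
Suppose that $B$ has no $\varepsilon_1$-collapse. On any subinterval of $(s,u)$, write $\psi$ as $B$ with at most three factors $H^{-1}$ inserted, and expand. This gives $\|\psi-B\|=O(\varepsilon/\varepsilon_1)\|B\|$. The displayed inequality then yields a collapse, a contradiction. Having a collapse is an open property, so the last assertion follows. ∎

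## 4. Expelling the creases

Until the final smoothing, all perturbations are smooth and supported outside the boxes of the bends. Small transverse sets are iterated by holonomy along the orbit of one of their points.

### 4.1. Cones and contacts

Let $Y$ be admissible on $U$. The lines $E^u$ and the forward images of crease directions along complete orbits form a compact forward invariant set. It avoids the lines $E^s$, so it is attracting in the projective bundle.

We may replace $U$ by a small neighborhood, in $U$, of its maximal invariant set. This does not change the maximal invariant sets of nearby fields. Over a compact neighborhood $U^+$ of $U$ we then have an *unstable cone field*, possibly with several components in each fiber. It is strictly invariant under all branches and is expanded at some rate $e^{3\lambda t}$. It is transverse to the creases and contains their forward images.

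An *unstable arc* is a short Lipschitz arc whose chords lie in one component of the cone. Stable cones and arcs are defined symmetrically. The same cones serve for $C^1$-close fields.

A *contact of precision $r$* is a passage within $r$ of a crease. It counts twice if it is within $r$ of a vertex.

**Lemma 4.1.** *After an arbitrarily small perturbation, there is $C_1$ such that:*

**(D)** *no piece of orbit in $U^+$ of length $t$ has three contacts of precision $e^{-C_1(t+1)}$.*

*Proof.* We first arrange that no periodic orbit of period below a given bound meets a crease. Let $p$ be the least period of those that do. Finitely many of them have period at most $1.5p$, because branches have isolated fixed points.

After a small perturbation, any periodic orbit of period at most $1.4p$ meeting a crease is the continuation of one of these, for one of its finitely many branches. A generic perturbation moves all these hyperbolic continuations off the creases. So $p$ is multiplied by at least $1.4$, and we repeat.

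Next, fix finitely many normal discs outside the boxes, whose cores are crossed at bounded time intervals and between any two boxes. On them we insert $\mathrm{id}+\sum a_i\xi_i$, with $a$ small. The $\xi_i$ are bump fields of norm at most one and with small supports, such that at each point of the cores two of them are orthonormal.

Consider a branch of length at most $n$ with three contacts at times $t_1\le t_2\le t_3$. Let $l(x,a)\in\mathbb R^3$ list the signed distances to the three crease lines, where $x$ is the initial point. At a vertex we use two non-parallel edges. By transversality, $\partial_xl$ has rank two and its singular values are at least $e^{-Cn}$. Let $c$ be a unit vector with $c\cdot\partial_xl=0$.

Transport $-c_1dl_1$ along $(t_1,t_2)$ and $c_3dl_3$ along $(t_2,t_3)$. This gives covectors $\alpha_k$ at the crossings $x_k$ of the discs, and
$$c\cdot\partial_{a_i}l=\sum_k\alpha_k(\xi_i(x_k)).$$
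The covectors annihilate an unstable direction before $t_2$ and a stable direction after it. Hence they decay exponentially on both sides of $t_2$. Some crossing of a core at bounded distance from $t_2$ carries a covector comparable to the largest one. The terms outside a bounded time window are negligible in comparison.

This window does not depend on the $\xi_i$. By the first step, the points $x_k$ in it are uniformly separated. If the supports are smaller than this separation, one term dominates the sum for a suitable $i$. Thus $l$ is a submersion, with least singular value at least $e^{-Cn}$.

Branches have $C^2$-norm at most $e^{Cn}$, and $e^{Cn}$ local branches cover all cases. So the set of $(x,a)$ with $|l|\le2r$ has measure at most $e^{Cn}r^3$. A parameter with $|l(x,a)|\le r$ for some $x$ contributes a set of points $x$ of area at least $e^{-Cn}r^2$. These parameters therefore have measure at most $e^{Cn}r$, for a larger $C$.

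By Borel–Cantelli, almost every $a$ satisfies (D) for large $t$ and has no exact triple contact. Increasing $C_1$ gives (D) for all $t$. ∎

Property (D) has the following consequence, with $C_0$ independent of $m$.

**(G)** *For each large $m$ there is $\ell_m$ such that an unstable arc of length at most $\ell_m$, staying in $U^+$ for time $m$, is cut by the creases into at most $C_0$ pieces. Each piece is expanded by at least $L/C_0$, where $L\ge e^{2\lambda m}$ is the Lipschitz constant of the holonomy on the $\ell_m$-neighborhood of the arc.*

Indeed, there are at most two contacts, and at most twelve edges at each. Moreover the cones make norms multiplicative, up to a constant, across a contact. For fixed $m$, (G) holds for nearby fields too.

By always following the longest piece, we see that an unstable arc which stays in $U^+$ has an iterate containing an unstable arc of length $\ell_m$.

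### 4.2. Opening holes

Let $Y$ be given by Proposition 3.1 and Lemma 4.1. By compactness, complete orbits passing close enough to a crease still have an $\varepsilon_1$-collapse. Fix $\beta>0$, small with respect to $\varepsilon_1$ and to the cone estimates. A *target* is one of the following:

- an attracting hyperbolic set disjoint from the creases;
- a saddle which misses the creases, has an $\varepsilon_1$-collapse, has period $p\ge\beta^{-2}$, and has Jacobian at most $e^{\beta p}$.

**Lemma 4.2.** *There are finitely many targets such that every unstable arc has an iterate which leaves $U$, meets the basin of a target of the first kind, or crosses the stable manifold of a target of the second kind.*

*Proof.* The conclusion is open with respect to the arc. By (G) and compactness, it suffices to find a target for one arc $\gamma$ of length $\ell_m$ whose iterates stay in $U$. Here $m$ is large and fixed. We count time in steps of length $m$, and normalize the length of $\gamma$ to a probability.

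*Regular times.* At each step, cut the iterates at the creases, and divide the pieces longer than $\ell_m$ into pieces of length between $\ell_m/2$ and $\ell_m$. Let $Z_k=\sum|I|/|I_k|$, where $I_k$ runs over the pieces at step $k$ and $I\subset\gamma$ is the preimage of $I_k$.

Distortion along pieces is bounded, since branches are smooth and uniformly hyperbolic. So (G) gives $Z_{k+1}\le Z_k/2+C$, and $Z_k$ is bounded. Consequently, the probability of passing within $r$ of a crease during step $k$ is at most $Cr$.

Call $k$ *regular* for $x\in\gamma$ if, for all $j\ge0$, the orbit stays at distance at least $\rho e^{-\lambda|j-k|}$ from the creases during step $j$. This fails with probability at most $C\rho$.

*Area.* Suppose that $0$ and $n$ are regular for $x$. Let $R_x$ be the rectangle of points which follow $x$ within $c\rho$ for $n$ steps under its branch. By hyperbolicity their orbits miss the creases.

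Let $J_n(x)$ be the Jacobian of the branch and $b_n(x)$ its norm. The rectangle has area comparable to $\rho^2/b_n(x)$, and the Jacobian on it is comparable to $J_n(x)$. If $R_x$ meets $R_{x'}$, then $|x-x'|\le C\rho/b_n(x)$.

For a disjoint family of rectangles we have $\sum J_n(x)\operatorname{area}(R_x)\le Cn$. Indeed, short flow boxes over their images overlap at most $Cn$ times. Taking a maximal disjoint family among the points with $J_n>n^2$, we see that these points have probability at most $C/(\rho n)$.

*Closing.* For small $\rho$ and large $n$, there is thus a point with $J_n\le n^2$ and with at most $\sqrt\rho\,n$ non-regular times in $[0,n]$.

Partition $U$ into finitely many cells much smaller than $\rho$. Go from the first regular time to the last regular time in the same cell, then to the next regular time, and repeat. This produces a bounded number of almost closed loops, which cover all but $\sqrt\rho\,n+O(1)$ steps. If $\rho$ is small, some long loop has mean logarithmic Jacobian less than $\beta/4$ per unit time.

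Anosov's closing lemma, applied to its branch, gives a periodic orbit $q$. Since the shadowing is exponential and both ends are regular, $q$ is a true orbit and has a point which is regular, with constant $\rho/2$, in both time directions. The local invariant manifolds of this point have size $c\rho$, and an iterate of $\gamma$ crosses the stable one. The mean logarithmic Jacobian of $q$ is less than $\beta/2$.

*A terminal class.* Consider all the saddles obtained in this way, from all such arcs; $\rho$ is the same for all. Write $q\to q'$ if an orbit missing the creases goes from $q$ to $q'$. This relation is transitive by the inclination lemma. Saddles with close regular points are related in both directions, so there are finitely many equivalence classes.

Among the saddles reached from $\gamma$, choose $q$ in a terminal class. The iterates of $\gamma$ accumulate on $W^u(q)$, so $W^u(q)\subset U$.

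If $\overline{W^u(q)}$ misses the creases, it is a hyperbolic set saturated by unstable manifolds. It is therefore attracting, and is a target.

Otherwise some orbit of $W^u(q)$ has a collapse. Moving it slightly, we may assume that it meets no crease until after the collapse. A small arc of $W^u(q)$ around it stays in $U$, so it reaches a saddle $q'$, and $q'\to q$. Hence $q$ has a transverse homoclinic orbit which misses the creases and has a collapse. The nearby periodic orbits which spend most of their time near $q$ are targets, and iterates of $\gamma$ cross their stable manifolds. ∎

Say that a field *leaks* from $U$ if every unstable arc has a point leaving $U$ in the future, and every stable arc has a point leaving $U$ in the past. By (G) and compactness, this is an open property when (D) holds. Put $\varepsilon_2=\varepsilon_1^{1/11}$.

**Proposition 4.3.** *After a perturbation of $C^1$-size $O(\varepsilon_2)$ and arbitrarily small $C^0$-size, the field is admissible on a set $U'$, satisfies (D), and leaks from $U'$. Up to the shrinking of §4.1, $U'$ is obtained from $U$ by removing trapping neighborhoods of finitely many attracting or repelling hyperbolic sets which miss the creases.*

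*Proof.* Apply Lemma 4.2 to $Y$ and to $-Y$, with distinct periodic targets. We turn each periodic target $z$ of $Y$ into a sink. Those of $-Y$ are treated symmetrically. There are three modifications, each supported in the zone where the previous one is linear.

*Dissipation.* By Franks' lemma, a perturbation of size $O(\beta)$ makes the return map linear near $z$, with determinant $|b|\le1/100$ and trace $|t|\ge10$. The cones are preserved.

*A small angle.* Suppose that $\angle(E^s,E^u)\ge\varepsilon_2$ along $z$. Then some segment has $\|B|E^s\|\ge\varepsilon_2^{-4}\|B|E^u\|$. Otherwise $\|B\|\le C\varepsilon_2^{-5}\|B|E^u\|$ on all segments, and there is no collapse. We may take this segment shorter than the period and, at the cost of a constant, with ends away from the boxes.

At its start, in unit eigencoordinates, insert
$$(u,s)\mapsto\big(u,\;s+\varepsilon_2^2\,g(u)\chi(s/L)\big).$$
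Here $g$ has compact support, $|g'|\le1$, $g(u)=u$ near $0$, $\chi$ is a bump function and $L$ is large. The size is $O(\varepsilon_2)$. The return map is triangular and remains uniformly hyperbolic, with the same eigenvalues. At the end of the segment the new angle is $O(\varepsilon_2^2)$. So in all cases the angle is $O(\varepsilon_2)$ at some point.

*The sink.* Let $A$ be the linear return map at that point. Let $e$ be a unit vector orthogonal to $E^s$, and $\xi$ the orthogonal coordinate along $E^s$. Then $c=\xi(Ae)$ satisfies $|t/c|=O(\varepsilon_2)$. In the coordinates $x=\xi(w)$, $y=\xi(A^{-1}w)$, we have $A(x,y)=(tx-by,x)$.

Choose a smooth odd monotone function $f$, with $1/4\le|f'|\le2|t|$, such that:

- $f(x)=\pm x/4$ for $|x|\le0.9$, and $|f(1)|\le1/2$;
- $|f'|\ge4$ for $|x|\ge1$, and $f(x)=tx$ for $|x|\ge3$.

Insert $w\mapsto w+c^{-1}(f(x)-tx)\chi(y/L)\,e$. For large $L$ its size is $O(\varepsilon_2)$. The new return map preserves the cone $|dy|\le8|dx|$ and has Jacobian at most $1/90$. In this cone it multiplies $|dx|$ by at least $3$ when $|x|\ge1$, and by at least $1/8$ everywhere.

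The origin is a sink whose basin contains $\{|x|\le1,\ |y|\le30\}$. An orbit which leaves $\{|x|\le3\}$ goes monotonically to infinity. So an orbit outside the basin visits $\{|x|\le1\}$ at most once, and the model is uniformly hyperbolic outside the basin.

Finally, a curve crossing a square $\{|x|,|y|\le R\}$ from left to right has an image which crosses the square of size $\max(3,R/2)$. Some iterate therefore meets the basin.

*Conclusion.* Now shrink the supports, keeping the models fixed up to homothety. An orbit which enters or leaves a model spends a long time near $z$. During this time its unstable directions converge to $E^u(z)$, and the bounded loss in the model is recovered. So the field is admissible on $U'$, where we remove neighborhoods of the new sinks and sources and of the targets of the first kind.

Suppose that an unstable arc never leaves $U'$. Passages near the models cause no cuts. Hence, as in (G), some iterate contains an arc which is unstable for $Y$ and has length $\ell$, with $\ell$ independent of the size of the supports.

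By Lemma 4.2 and compactness, within a bounded time such an arc leaves $U$, enters a removed neighborhood, or crosses a fixed small rectangle around a periodic target. These properties survive $C^0$-small perturbations. In the last case, further iterates cross smaller and smaller rectangles and meet the basin of the sink. All three cases are contradictions.

This argument is uniform for $C^1$-close fields, so we may apply Lemma 4.1 once more. ∎

### 4.3. Sliding the creases into the holes

From now on $Y$ is admissible on $U$, satisfies (D), and leaks from $U$.

**Lemma 4.4.** *For every $\eta>0$ there are $\delta_0>0$ and a $C^1$-neighborhood of $Y$ in which the following holds. Every unstable arc of length $\delta<\delta_0$ contains a point $y$ with this property: each pseudo-orbit which starts within $\delta^{1+\eta}$ of $y$, and whose error during $[t,t+1]$ is at most $\delta^{1+\eta}e^{\lambda t}$, reaches distance $\delta_0$ from $U$. The same holds for stable arcs in the past.*

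*Proof.* Take $m$ large and follow the longest piece in (G). Let $L_1,L_2,\dots$ be the successive Lipschitz constants. After $i$ steps the length is at least $C_0^{-2i}\delta L_1\cdots L_i$. So the arc reaches length $\ell_m$, or leaves $U^+$, after $i\le C\log(1/\delta)/m$ steps. For large $m$ we have $C_0^{2i}\le\delta^{-\eta/2}$.

By compactness, some point of this last arc reaches a definite distance from $U$ in bounded time. Let $y$ be its preimage. Since $L_j\ge e^{2\lambda m}$, the distance between the pseudo-orbit and the orbit of $y$ at any step $j\le i$ is at most
$$C_m\,\delta^{1+\eta}L_1\cdots L_j\le C'_m\,\delta^{\eta/2}.$$
It remains small during the bounded time that follows. ∎

**Proposition 4.5.** *After an arbitrarily $C^1$-small perturbation, no complete orbit in $U$ meets a crease.*

*Proof.* Let $C$ be such that branches of length $t\ge1$, and their inverses, have $C^2$-norm at most $e^{Ct}$. Put $r=e^{-C_2n}$, where $C_2\ge100C$ is so large that no piece of orbit of length $4n$ has three contacts of precision $r$.

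Put $N=c_0n$, with $c_0<1/10$ and $Cc_0<\lambda/10$. Let $\varepsilon_3$ be the size allowed for the perturbation. We choose $\eta$ small with respect to all these constants, and then let $n\to\infty$.

*Double contacts.* Let $\mathcal P$ be the set of points which are the last contact of a piece of orbit of length at most $n$ having two contacts of precision $r^9$.

Two points of $\mathcal P$ at distance less than $r^2$ are in fact at distance less than $r^8$. Indeed, their backward orbits stay close, and triple contacts are excluded. So either they are near the same vertex, or they follow the same branch from the same edge to the same edge. In the second case transversality gives the bound. Thus $\mathcal P$ splits into $r^2$-separated clusters of diameter at most $r^8$.

For each cluster, take an unstable arc of length $r^6$ through its image just after the box. Insert there a translation which sends this image to within $O(r^8)$ of the point given by Lemma 4.4, cut off at radius $r^3$. We call these insertions *pushes*. The resulting field $Y_1$ is $O(r^3)$-close to $Y$ in the $C^1$ topology, and $Y_1-Y$ is $C^2$-bounded.

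**Claim.** *A complete $r^{12}$-pseudo-orbit of $Y_1$ in $U$ does not have two contacts of precision $r^{10}$ within time $n-1$.*

It is an $O(r^6)$-pseudo-orbit of $Y$, so it has no three contacts of precision $r/2$ within time $3n$. Each push that it meets follows two such contacts.

Suppose the claim fails. No push can occur between the two contacts, so the second one belongs to $\mathcal P$. It is followed by a push, and no other push occurs for time $n$. From then on, the errors with respect to $Y$ are $O(r^{12})$ up to time $n$ and $O(r^6)$ afterwards. Since $6\eta C_2<\lambda$, Lemma 4.4 shows that the pseudo-orbit leaves $U$. This proves the claim.

*Simple contacts.* Let $\Gamma$ be the set of crease points lying on complete $r^{12}$-pseudo-orbits of $Y_1$ in $U$. Let $J$ be its closed $r^{13}$-neighborhood in the creases. By the claim, $J$ is a finite union of segments away from the vertices. The tube of length $N$ over the $r^{13}$-neighborhood of $J$ is embedded and meets no further crease.

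Put $\delta=r^{15}$, and divide $J$ into consecutive arcs of length about $\delta$. Each is a stable arc, and its image across the box is an unstable arc. Use Lemma 4.4 for $Y_1$ to choose in them, alternately, points $y^-$ which escape in the past and points $y^+$ which escape in the future.

Let $v$ be a smooth vector field on $J$, with $|v'|\le1$, vanishing at these points and near the ends of $J$. Near $\Gamma$ we require that it flows from the $y^-$ to the adjacent $y^+$, with speed comparable to the distance to its zeros. In time $O(1+\eta\log(1/\delta))$, its flow brings every point of $\Gamma$ which is not $\delta^{1+\eta}$-close to some $y^-$ to within $\delta^{1+\eta}$ of some $y^+$.

Transport $v$ by holonomy to the surface swept by $J$, taking it orthogonal to $Y_1$. The transported field has size at most $\delta e^{CN}$. Its derivative along the surface is $O(1)$, because the conjugacy is one-dimensional and its nonlinearity contributes only $O(\delta e^{10CN})$.

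Multiply it by $\varepsilon_3$ and by a cutoff which vanishes in the boxes and outside the times $[1,N]$. Extend it to the $r^{14}$-neighborhood of the surface, and add it to $Y_1$. The resulting field $Y_2$ is $O(\varepsilon_3)$-close to $Y_1$. It is tangent to the surface, and slides the points of $J$ along $v$ for a time at least $\varepsilon_3N/2$. Since $\eta$ is small, this exceeds the time required above.

Suppose that a complete orbit of $Y_2$ in $U$ meets a crease at $x$, at time $0$. Then $x\in\Gamma$. By the claim, for $|t|\le n/2$ the orbit meets the support of $Y_2-Y_1$ only during its own passage along the surface. For $|t|\ge n/2$, its errors with respect to $Y_1$ are at most
$$\delta e^{CN}\le\delta^{1+\eta}e^{\lambda|t|}.$$
If $x$ is $\delta^{1+\eta}$-close to some $y^-$, the orbit leaves $U$ in the past. Otherwise it joins, along the surface, the $Y_1$-orbit of a point $\delta^{1+\eta}$-close to some $y^+$, and it leaves $U$ in the future. Both cases are contradictions. ∎

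### 4.4. Proof of Theorem 2

The singular classes are isolated, and their hyperbolic or singular hyperbolic structure persists on neighborhoods. Replace $X$ by a nearby smooth Kupka–Smale field. The rest of its chain recurrent set is compact and non-singular. Remove from it all sinks, sources and normally hyperbolic irrational tori. These are isolated classes, so what remains is a compact set $\Lambda$ as in Section 3.

Apply Proposition 3.1. Only finitely many of the removed classes are not contained in the interior of $U$, so we may take $U$ disjoint from those. Then apply Lemma 4.1 and Propositions 4.3 and 4.5.

The maximal invariant set in $U'$ is now hyperbolic and misses the surfaces swept by the creases inside their boxes. Mollify the field near these surfaces. This is a $C^0$-small change, which leaves that maximal invariant set unchanged. We obtain a smooth field $Y$ which is $O(\varepsilon_2)$-close to $X$ in the $C^1$ topology.

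All the perturbations made after the choice of $U$ were arbitrarily $C^0$-small. By upper semicontinuity, each class of $Y$ lies in $U$ or near a class outside $U$. A class in $U$ lies in $U'$ or in one of the removed trapping neighborhoods, and is hyperbolic in both cases.

The chain recurrent set of $Y$ is thus contained in finitely many hyperbolic sets, singular hyperbolic sets and normally hyperbolic tori. Domination persists near these sets, so no field near $Y$ has a homoclinic tangency. We conclude by (K1). ∎

## 5. Domination on the singular classes

Let $X$ be generic, and let $C(\sigma)$ be a non-trivial class containing a singularity $\sigma$. Reversing time if necessary, we assume that $\dim W^u(\sigma)=1$. Generically, singularities have simple eigenvalues and non-zero divergence. By (K1), it suffices to show that the regular part of $C(\sigma)$ is dominated. **We assume that it is not.**

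Chain relations are closed conditions on the field, so they are locally constant near a generic field. With (K2), this gives a neighborhood $\mathcal U$ of $X$ in which the singularities of $C(\sigma)$ remain in one class, together with their one-dimensional unstable manifolds.

A *trap* is a compact transverse disc which is sent into its interior by a continuous return map. We have:

**(∗)** *For no field of $\mathcal U$ does one of these separatrices enter a trap.*

### 5.1. Flexible separatrices

Fix $\varepsilon>0$ small with respect to $\mathcal U$. A lemma of Mañé (see [Bo]) gives $\ell$ with the following property. If two lines satisfy $\|\psi_\ell|E\|>\frac12\|\psi_\ell|F\|$, then an $\varepsilon$-perturbation of the cocycle sends $F$ to $\psi_\ell E$.

Call a segment of orbit *flexible* if every pair of lines transported along it satisfies this inequality somewhere. Along such a segment, any initial line can be sent to any final line.

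Every forward half of a separatrix contains a flexible segment. Otherwise, passing to limits and using (K2), every regular orbit of $C(\sigma)$ would carry an $\ell$-dominated splitting. Such splittings are unique, hence continuous, contrary to our assumption.

Fix two disjoint flexible segments on each separatrix. They remain flexible in a small neighborhood $\mathcal U_1$ of $X$.

**Lemma 5.1.** *Let $Y\in\mathcal U_1$ be smooth. Let $D,D'$ be discs transverse to a separatrix at points $o,o'$, before and after the two segments, and let $\gamma\subset D'$ be a smooth curve through $o'$. There is $\delta>0$ with the following property.*

*Let $y_n\to o$ in $D$, with $r_n=|y_n-o|>0$. Let $c_n$ be smooth arcs through $y_n$, of length at most $\delta r_n$, whose direction varies by at most $\delta$. Then for infinitely many $n$ there is an $O(\varepsilon)$-perturbation whose holonomy sends $c_n$ into $\gamma$. It preserves the separatrix and is supported in any given tube around it between $o$ and $o'$.*

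*Proof.* We may assume that the direction of $y_n-o$ converges. Use the first segment and Franks' lemma to send the limit direction to the tangent of $\gamma$. Then $y_n$ lands within $o(r_n)$ of $\gamma$, at a distance comparable to $r_n$ from $o'$.

Use the second segment, along the orbit of $y_n$ and in a tube of radius $cr_n$, to send the tangent of $c_n$ to the same direction. For small $\delta$, the arc stays where these insertions are affine. Its image has slope $O(\delta)+o(1)$ with respect to $\gamma$. A last insertion of that size, in a ball of radius $cr_n$, puts it into $\gamma$. ∎

### 5.2. Dissipative periodic orbits and singularities

**Proposition 5.2.** *For each smooth Kupka–Smale $Y\in\mathcal U_1$ there is $\beta>0$ such that every periodic orbit attainable from $\sigma$ has mean divergence larger than $\beta$.*

*Proof.* Let $q$ be an attainable periodic orbit with mean divergence at most a small $\beta$. By (K4) we may assume that a separatrix $\Gamma$ of $\sigma$ lies in $W^s(q)$, the field being still smooth.

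Add a radial contraction of size $O(\beta)$ near $q$, in coordinates which straighten $W^s_{loc}(q)$. This keeps the connection and makes $q$ hyperbolic and area contracting. By (∗), $q$ is a saddle.

We next close the cycle. Let $\mathcal S$ be the Baire space of nearby fields which keep the connection. Fix a point $o\in\Gamma$ before the flexible segments, and a small ball $B$ around it. Fields whose periodic orbits are all hyperbolic are dense in $\mathcal S$.

For these fields $o$ is attainable from $q$, since $\Gamma$ is chain recurrent. By (K4b), a small perturbation makes $W^u(q)$ enter $B$. We restore the connection by a small perturbation inside $B$, which does not affect the first entrance.

Hence $o\in\overline{W^u(q)}$ for a generic field of $\mathcal S$. This closure then contains a point of $W^s(\sigma)\setminus\{\sigma\}$. By (K4a), applied away from $\overline\Gamma$, we connect $q$ to $\sigma$. After further small perturbations, the field is smooth, is linear near $q$, and has this connection transverse.

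Now $W^u(q)\cap D$ contains a curve converging to $o$, whose backward orbits avoid a tube around the flexible segments. Lemma 5.1 sends an arc of it into $W^s(q)$ and preserves $\Gamma$. So a transition map sends an interval $I\subset W^u_{loc}(q)$ onto an interval $I'\subset W^s_{loc}(q)$.

Let $\lambda_s,\lambda_u$ be the multipliers of $q$. Consider the rectangle whose stable coordinate lies in a neighborhood of $I'$ and whose unstable coordinate lies in $\lambda_u^{-k}I$. It returns within $O(|\lambda_s|^k)=o(|\lambda_u|^{-k})$ of $I'$. A translation of size $O(|\lambda_u|^{-k})$ near $I'$ makes it a trap which meets $W^u(q)$.

Finally, an arbitrarily small push makes $\Gamma$ pass near $q$ and follow $W^u(q)$ into the trap. This contradicts (∗). ∎

**Proposition 5.3.** *Every singularity of $C(\sigma)$ has positive divergence.*

*Proof.* Let $\sigma'\in C(\sigma)$ have negative divergence, and suppose first that $\dim W^u(\sigma')=1$. By (K4), there is a smooth nearby field, linear near $\sigma'$, with a homoclinic loop outside the strong stable manifold.

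In suitable sections, with $W^s_{loc}(\sigma')=\{x=0\}$, the passage near $\sigma'$ is
$$\Pi(x,y)=x^S(v+yv'),\qquad|x^Sv|\asymp x^{\alpha},\quad|x^Sv'|\asymp x^{\alpha'}.$$
Here $-S$ is the stable block divided by the unstable eigenvalue, and $\alpha\le\alpha'$ are the real parts of the eigenvalues of $S$. When they are real, $v'$ is the strong stable eigenvector. We have $\alpha+\alpha'>1$.

Apply Lemma 5.1 to the arcs $\Pi(\{|x-a|\le\delta'a,\ y=0\})$, where $\delta'$ is small and $a\to0$, with $\gamma=\{x=0\}$. Then translate by $(a,0)$. For a large constant $C$, the rectangle $\{|x-a|\le\delta'a,\ |y|\le Ca^\alpha\}$ returns with
$$|x-a|=O(a^{\alpha+\alpha'})=o(a),\qquad|y|<Ca^\alpha.$$
It is a trap, and the separatrix enters it at $(a,0)$. This contradicts (∗).

If $\dim W^u(\sigma')=2$, take the same model for the reversed flow. Now $\alpha+\alpha'<1$. Along a sequence $a\to0$ the direction of $\partial_x\Pi(a,0)$ converges. We may assume that the global map sends the limit direction transversally to $\{x=0\}$. A translation of size $O(a^\alpha)$ makes $(a,0)$ fixed by the return map.

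For $|x-a|\le\delta'a$ and $|y|\le Ca$, the return map expands $x$ at a rate comparable to $a^{\alpha-1}$, and its $y$-derivative is $O(a^{\alpha'})$. So $(a,0)$ is a saddle, with Jacobian comparable to $a^{\alpha+\alpha'-1}\gg1$. Its unstable curve extends a distance comparable to $a^\alpha\gg a$ on each side, and crosses $\{x=0\}$.

In the original time direction, this is an area contracting saddle whose stable manifold meets $W^u(\sigma')$ transversally. It is robustly attainable from $\sigma$, which contradicts Proposition 5.2. ∎

### 5.3. Measures with vanishing top exponent

**Proposition 5.4.** *Let $Y\in\mathcal U_1$ be smooth and Kupka–Smale. No non-singular ergodic measure with $\chi^+=0$ has its support attainable from $\sigma$.*

Suppose that $\mu$ is such a measure. It is not periodic. Choose a regular non-periodic point $z\in\operatorname{supp}\mu$, and let $\rho,\mathcal V$ be given by (K4a) for $Y$, $z$ and $\mathcal U$.

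Let $D$ be a small normal disc at $z$, with return map $P$ and induced ergodic probability $\nu$. Write $x_k=P^kx$. From now on $\chi^\pm$ are the exponents of $P$.

The return time is integrable. For almost every radius of $D$, so is the logarithm of the distance to $\partial D$ of the crossings of a larger disc. Hence there is a function $L\ge2$, with $\log L\in L^1(\nu)$, such that $P^{\pm1}$ are smooth on $B(x,1/L(x))\subset D$, with $C^2$-norms and inverse derivatives bounded by $L(x)$.

Put $d_n(x)=\min_{1\le m\le n}|x_m-x|$. It is positive and tends to zero almost everywhere. When $\chi^-<0$, let $E\oplus F$ be the Oseledets splitting.

**Lemma 5.5.** *For every $\eta>0$ there are $C$ and, for large $n$, sets $G_n$ of measure larger than $0.99$, on which for all $k,m\ge0$:*
$$\|DP^m(x_k)\|\le Ce^{\eta(k+m)},\qquad L(x_k)\le Ce^{\eta k},\tag{5.1}$$
$$d_n(x_k)\ge C^{-1}e^{-\eta k}d_n(x).\tag{5.2}$$
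*If $\chi^-=0$, then also $\|DP^k(x)^{-1}\|\le Ce^{\eta k}$, and $G_n$ does not depend on $n$. If $\chi^-<0$, then $\|DP^k|F(x)\|$ and $\sin\angle(E,F)(x_k)$ are at least $C^{-1}e^{-\eta k}$.*

*Proof.* Everything except (5.2) holds on a Pesin block. If $\chi^-=0$, so does (5.2), because $P^{-k}$ sends $B(x_k,C^{-1}e^{-\eta k}r)$ into $B(x,r)$.

In general, let $f_n=\log(d_n\circ P^m/d_n)$. It is bounded above by an integrable function independent of $n$, and $\limsup_nf_n\le\log\|DP^m\|$. As a coboundary with integrable positive part, it has mean zero. Hence
$$\limsup_n\int f_n^-\,d\nu=\limsup_n\int f_n^+\,d\nu\le\int\log^+\|DP^m\|\,d\nu=o(m).$$
For large $m$, the maximal ergodic inequality for $P^m$ gives (5.2) at the multiples of $m$, with $\eta/2$, outside a set of small measure. The other times follow by comparison with the next multiple, since $L$ is tempered. ∎

**Lemma 5.6.** *There is a universal $\theta>0$ with the following property. Let $|\cdot|_x$ be a measurable family of Euclidean norms, and put $s=\min_{1\le m\le n}|x_m-x|_x$. For large $n$, with probability at least $3/4$, there is $R\in[s,2s]$ such that no $x_m$ with $1\le m\le n$ satisfies $R<|x_m-x|_x\le R+\theta s$.*

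*Proof.* Let $\theta=2^{-p}$, and call $x$ bad if there is no such $R$. By Lusin's theorem, it suffices to work on a compact set $\Delta$ where the norm is within a factor $2$ of a constant one. Let $\Delta'$ be a neighborhood with $\nu(\Delta')\le2\nu(\Delta)$. We may ignore the points whose $3s$-ball is not contained in $\Delta'$.

Let $S=\{x_0,\dots,x_{2n}\}\cap\Delta'$. Let $N_i$ be the number of dyadic squares of side $2^{-i}$, for the constant norm, which meet $S$.

The bad points of $\Delta$ among $x_0,\dots,x_n$ with $s\in(2^{-i-1},2^{-i}]$ are $c2^{-i}$-separated. Within distance $3s$ of each of them there are $c/\theta$ points of $S$ which are $\theta s$-separated. So their number is at most $C\theta(N_{i+p}-N_i)$.

Summing over $i$ gives at most $C\theta p\,\#S$ bad points. Integrating over $x$ shows that the bad proportion of $\Delta$ is $O(\theta p)$. ∎

The next lemma closes an orbit by jumps which are small compared with the distances between the strands met afterwards.

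**Lemma 5.7.** *For small $\eta$ there is $C_*$ with the following property. For every $N$ there is $H$ such that, for arbitrarily small $s$ and arbitrarily large $j$, one can find $x\in\operatorname{supp}\nu$, a cycle $p_0,\dots,p_j=p_0$, a set of times $I\subset[1,H]$ and radii $r_i\in[s/H,Hs]$ as follows. With $\varrho_k$ the distance from $p_k$ to the other points of the cycle:*

1. *$p_{k+1}=P(p_k+v_k)$, where $v_k=0$ for $k\notin I$ and $|v_i|\le5r_i/N$ for $i\in I$;*
2. *$p_k=x_k$ for $k>\max I$, while for $k\le\max I$ one has $|p_k-x_k|\le Hs$, $\varrho_k\ge s/H$ and $L(x_k)\le H$;*
3. *for $i\in I$, the point $x_i$ satisfies (5.1), and $\varrho_k\ge C_*^{-1}e^{-2\eta(k-i)}r_i$ for $i\le k<j$.*

*Proof.* In each of the two cases below we define norms $|\cdot|_x$ which depend on $N$ but not on $n$. For large $n$, we choose $x$ as in Lemma 5.6. Outside a set of small measure, all the quantities attached to the times up to $\max I$ are bounded independently of $n$. So $P^k$ is affine up to $O(s^2)$ on the relevant balls at these times.

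Let $j\ge1$ be the first time at which $v=x_j-x$ satisfies $|v|_x\le R$. It tends to infinity with $n$. We shall take $p_k=P^k(x+u_k)$, with $u_0=v$, $|u_k|_x\le R$, and $u_k=0$ for $k>\max I$.

Let $A_k=DP^k(x)$, and let $\iota_k$ be the inradius of the image under $A_k$ of the unit ball of $|\cdot|_x$. The ball of radius $R+\theta s$ contains no $x_m$ with $0<m<j$. The open ball of radius $s$ contains none with $0<m\le n$. Therefore, for $k\le\max I$,
$$\varrho_k\ge\theta s\,\iota_k/2,\qquad d_n(x_k)\ge s\,\iota_k/2.\tag{5.3}$$

*Case $\chi^-=0$.* Let $I$ consist of the first $N$ positive visits to $G_n$, and let $Q_i=A_i^{-1}(A_i^{-1})^*$. Among the Euclidean norms of unit area at $x$, choose one minimizing the proper function $\sum_{i\in I}\log\operatorname{tr}Q_i$. This is the normalization of [Ty]. At a minimum,
$$\sum_{i\in I}\frac{Q_i}{\operatorname{tr}Q_i}=\frac N2\,\mathrm{Id}.$$
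Put
$$u_k=\frac2N\sum_{i\in I,\ i\ge k}\frac{Q_iv}{\operatorname{tr}Q_i},\qquad r_i=s\,\iota_i.$$
The operators in this formula are symmetric and lie between $0$ and $\mathrm{Id}$, so $|u_k|_x\le R$. The inequality $|A_iQ_iv|/\operatorname{tr}Q_i\le\iota_i|v|_x$ gives (1). For $k\le\max I$, (3) follows from (5.3) and $\iota_k\ge C^{-1}e^{-\eta(k-i)}\iota_i$.

*Case $\chi^-<0$.* Choose $f\in F(x)$ of unit length, and $e\in E(x)$ so long that $|A_ke|\ge|A_kf|$ for $k\le2N$. Declare $(e,f)$ orthonormal. Then
$$\iota_k\ge\tfrac12\min(|A_ke|,|A_kf|)\,\sin\angle(E,F)(x_k).$$
With probability at least $0.98$, there are $N$ visits to $G_n$ during $[1,2N]$. At each of them, remove from $u_k$ a fraction $1/N$ of the $f$-component of $v$, and put $r_i=s|A_if|$.

After this, $|p_k-x_k|\le3s|A_ke|$. Since $\eta<|\chi^-|/2$, this decays faster than the lower bound (5.2). At a later visit $i$ to $G_n$, at bounded time, we therefore have $3s|A_ie|\le d_n(x_i)/N$. There we remove the rest of $u_k$, and put $r_i=d_n(x_i)$. These $N+1$ times form $I$, and (1) holds.

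For $k\le\max I$ we have
$$\varrho_k\ge c\,\theta\,\min\big(d_n(x_k),\,s|A_kf|\big)\,\sin\angle(E,F)(x_k).$$
This follows from (5.3), unless $k>2N$ and $3s|A_ke|\le d_n(x_k)/2$. In that case $\varrho_k\ge d_n(x_k)/2$ directly. Since $d_n(x_i)\ge r_i/(4C)$ for all $i\in I$, Lemma 5.5 gives (3) for $k\le\max I$.

*Later times, in both cases.* Let $k>\max I$. For $a>\max I$, we have $|x_a-x_k|\ge d_n(x_{\min(a,k)})$, and (5.2) at $x_i$ gives the required bound. For $a\le\max I$, we have $|p_a-x_k|\ge s/H$. This suffices when $k$ exceeds a bound depending on $H$. For smaller $k$, the distance is much larger than $s$. ∎

*Proof of Proposition 5.4.* Put $\zeta=1/(100\rho)$. Choose $\omega\ll\zeta$ so that insertions of size $O(\omega/\zeta)$ stay in $\mathcal V$. Then choose $\eta\ll\omega$, and then $N$ large. Put $\tau=N^{-1/2}$. Apply Lemma 5.7, and reduce each $\varrho_k$ to at most $\min(\sqrt s,1/(2L(x_k)))$. Its conclusions remain valid.

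*A sink.* At each $p_k$, insert a radial *damping*, supported in $B(p_k,\varrho_k/3)$ and equal to the homothety of ratio $1-\omega$ on $B(p_k,\varrho_k/6)$. For $i\in I$, follow it by the translation $v_i$, cut off in $B(p_i,\tau r_i)$. This second insertion has size $O(\tau)$. The cycle becomes a periodic orbit.

Let $(y_k)$ be an orbit starting in $B(p_i,2\tau r_i)$, with $i\in I$. The difference $y_k-p_k$ evolves by $(1-\omega)DP(x_k)$, up to relative errors of two kinds. They are $O(\tau)$ at the times of $I$, and $O\big(L(x_k)^2(|y_k-p_k|+|p_k-x_k|)\big)$ at all times. By (5.1) at the times of $I$, and Gronwall's inequality,
$$|y_k-p_k|\le C'e^{-\omega(k-i)/2}|y_i-p_i|\qquad(i\le k\le j),$$
with $C'$ independent of $N$. By Lemma 5.7(3), the right side is less than $\varrho_k/12$ if $N$ is large, so the dampings do act as homotheties.

The passage from time $0$ back to time $i$ costs a factor independent of $j$. Hence the cycle is a sink. Let $S$ be the union of the closed balls $B(p_i,2\tau r_i)$ and of very small closed balls around the other points $p_k$. Orbits starting in $S$ converge to the sink, and stay in the balls $B(p_k,\varrho_k/12)$.

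*Capturing the separatrix.* The interior of $S$ meets $\operatorname{supp}\mu$. By (K4b), there is $\widetilde Y$ arbitrarily close to $Y$ for which a separatrix reaches $S$. Let $w$ be its first point in $S$, and $\Xi$ the finite set of its earlier crossings of $D$.

Multiply the displacement of each damping by a smooth cutoff which equals $0$ where $d(y,\Xi)\le\zeta|y-p_k|/2$, and $1$ where $d(y,\Xi)\ge\zeta|y-p_k|$. The size is now $O(\omega/\zeta)$. The sink is unchanged, and all supports are at a distance from $\Xi$ bounded below independently of $\widetilde Y$.

Add the corresponding perturbation to $\widetilde Y$. If $\widetilde Y$ is close enough to $Y$, the resulting field lies in $\mathcal V$, and its separatrix still passes through $\Xi$ and $w$. The convergence to the sink used below is uniform, so it also survives the replacement of $Y$ by $\widetilde Y$.

Let $(y_k)$ be the orbit of $w$ under the full dampings. If $d(y_k,\Xi)\ge\zeta|y_k-p_k|$ for all $k$, then $w$ is in the basin of the sink, contradicting (∗).

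Otherwise, let $k$ be the last time at which this inequality fails. Some point within $2\omega|y_k-p_k|$ of $y_k$ has the same image under the cut-off damping as $y_k$ has under the full one. That point is in the basin. So the ball of center $y_k$ and radius $2\zeta|y_k-p_k|$ meets both the separatrix and the basin.

The $\rho$ times larger ball misses the orbit of the sink, and hence so does its tube. By (K4a), some field of $\mathcal U$ has its separatrix in the basin of the sink. This contradicts (∗). ∎

### 5.4. Proof of Theorem 1

Take a smooth Kupka–Smale field $Y$ very close to $X$. Let $A$ be the compact invariant set of points attainable from $\sigma$. By (K2) it lies near $C(\sigma)$, so its singularities have positive divergence by Proposition 5.3.

The set $A$ has arbitrarily small forward invariant neighborhoods. For every $t>0$, each of them contains a point where $\det D\varphi_t\le1$. Taking limits of empirical measures, and then an ergodic component, we obtain an ergodic measure $\mu$ on $A$ with $\int\operatorname{div}Y\,d\mu\le0$.

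This measure is not carried by a singularity, and $\chi^-+\chi^+\le0$. If $\chi^+\ne0$, then (K5) gives attainable periodic orbits which contradict Proposition 5.2. If $\chi^+=0$, we contradict Proposition 5.4.

So the regular part of $C(\sigma)$ is dominated. This proves Theorem 1 and, with Theorem 2, the Main Theorem. ∎
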